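\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\A{\mathbb A}
\def\S{\mathbb S}
\def\ep{\varepsilon}
\def\ov{\mathrel{\triangleright}}
\DeclareMathOperator{\lk}{lk}

\begin{document}
\title[Right-handed geodesic flows]{Right-handed geodesic flows and
quarter-pinched metrics on the two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We show that the geodesic flow of a Riemannian metric on
$\S^2$ with curvature $K\geq 1$ and injectivity radius at least $\pi/2$ lifts
to a right-handed flow on $\S^3$. This applies whenever $1\leq K\leq 4$, and it
proves the conjecture of A. Florio and U. Hryniewicz that $1/4$ is the optimal
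pinching constant for right-handedness. The proof rests on a criterion for
right-handedness in terms of the return map to an annular surface of section.
\end{abstract}

\maketitle

\section{Introduction}

A flow without rest points on $\S^3$ is said to be {\em right-handed} if any two
of its trajectories link positively, in an asymptotic sense recalled in section
two. The simplest examples are the Hopf flow and the Reeb flows of ellipsoids in
$\C^2$. The notion is due to Ghys \cite{G}, who showed that in a right-handed
flow {\em every} non-empty finite collection of periodic orbits binds an open
book whose pages are global surfaces of section. This may be compared with the
theorem of Hofer, Wysocki and Zehnder \cite{HWZ}, which provides {\em one}
periodic orbit bounding a disc-like global surface of section for any
dynamically convex Reeb flow on $\S^3$.

Geodesic flows on $\S^2$ lift to Reeb flows on $\S^3$, and one may ask for
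geometric conditions which ensure either property. Harris and Paternain
\cite[Theorem B]{HP} proved that a Finsler metric with $K\geq\delta>0$ is
dynamically convex if its shortest geodesic loop has length
$\ell>\pi/\sqrt{\delta}$. It follows that a Riemannian metric is dynamically
convex if $K_{\min}/K_{\max}>1/4$. The pinching conditions obtained in this way
were shown to be sharp by Hryniewicz and Salom\~ao \cite{HS}. The application
given in \cite{HP}, that there are two or infinitely many closed geodesics, is
now known for all Finsler metrics on $\S^2$ \cite{CHHL}.

Much less has been known about right-handedness. Call a Riemannian metric of
positive curvature {\em $\delta$-pinched} if $K_{\min}/K_{\max}\geq\delta$.
Florio and Hryniewicz \cite{FH} proved that the lifted flow is right-handed when
$\delta>\delta_*$, for an explicit constant $\delta_*$ slightly below $0.7225$,
and they asked for the optimal constant. Their conjecture that it equals $1/4$
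is recorded by Dehornoy and Rechtman \cite{DR}, who verified it for spheres of
revolution and showed that no smaller constant is possible. (The orientation
convention in \cite{DR} is the opposite of ours, so these flows are called
left-handed there.)

The method of \cite{FH} uses a disc-like section. We use instead an annulus
bounded by a Hopf link. Its return map will be called {\em admissible} if,
roughly speaking, it advances each point by less than a full turn of the
annulus, it turns each pair of points clockwise by less than half a turn, and it
is a product of two maps, each of which carries some foliation by graphs to
another. The precise conditions are in section two, and they involve neither a
contact form nor an invariant volume.

\medskip

\noindent{\bf Theorem A.} {\it A flow on $\S^3$ which has an annular section
with admissible return map is right-handed.}

\medskip

For geodesic flows we apply this to the lift of a Birkhoff annulus, and obtain:

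\medskip

\noindent{\bf Theorem B.} {\it Consider a Riemannian metric on $\S^2$ with
$K\geq\delta>0$ and with injectivity radius at least $\pi/(2\sqrt{\delta})$. Then
its geodesic flow lifts to a dynamically convex and right-handed Reeb flow on
$\S^3$.}

\medskip

In particular every $1/4$-pinched metric is right-handed, the limiting case
included, and the conjecture follows (Corollary \ref{pinch}). The hypothesis on
the injectivity radius says that $\ell\geq\pi/\sqrt{\delta}$ and that there are no
conjugate points at distance less than $\pi/(2\sqrt{\delta})$. Thus Theorem B
strengthens the conclusion of \cite[Theorem B]{HP}, but only for Riemannian
metrics which satisfy this extra condition on conjugate points. We do not know
whether the hypotheses of \cite{HP} alone imply right-handedness.

In section two we write the linking number of two orbits as a sum of
non-negative terms. As in \cite{FH}, we pass from the linearised flow to pairs of
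orbits by a theorem of Florio \cite{Fl}. The remaining negative contributions are
absorbed by a variant of Corteel's identity for the crossings and alignments of a
permutation \cite{C}. In section three we show that the terms cannot all vanish,
by a comparison argument in the spirit of the theory of twist maps. Theorem A is
proved in section four, and the last two sections contain the geometry.

\section{Linking numbers and annular sections}

\subsection{Right-handed flows}

We follow \cite[Section 2]{FH}. Let $\phi^t$ be a smooth flow without rest points
on the oriented sphere $\S^3$. If $\phi^T(p)$ is close to $p$, let $k(T,p)$ be the
loop obtained by closing the trajectory $\phi^{[0,T]}(p)$ with a short straight
segment in a flow box around $p$. When two such loops meet, the closing segments
are perturbed slightly in the $C^1$ sense, and the least favourable perturbation
is taken. The flow is {\it right-handed} if the following two conditions hold.

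\begin{enumerate}
\item[(R1)] Let $\mu,\nu$ be ergodic invariant probability measures which are not
both carried by the same periodic orbit. For $\mu\times\nu$-almost every $(p,q)$
there is $c>0$ such that
\[\liminf_{j\to\infty}\frac{\lk(k(T_j,p),k(T'_j,q))}{T_jT'_j}\geq c\]
whenever $T_j,T'_j\to\infty$, $\phi^{T_j}(p)\to p$ and $\phi^{T'_j}(q)\to q$.
\item[(R2)] Along each periodic orbit, the linearised flow has positive rotation
number with respect to the Seifert framing.
\end{enumerate}
For a Reeb flow with contact form $\lambda$ the orientation is that of
$\lambda\wedge d\lambda$.

\subsection{Admissible return maps}

Write $z=x+iy$ for points of $\C$. We call $x$ the abscissa and $y$ the height.
Let $\mathcal D$ be the group of orientation preserving diffeomorphisms $f$ of
$\C$ which commute with $z\mapsto z+1$ and for which $f(z)-z$ is bounded. For
$f\in\mathcal D$ there is a unique continuous function $W_f$ on pairs of distinct
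points such that
\[W_f(P,Q)\equiv\arg(fQ-fP)-\arg(Q-P)\pmod{2\pi}\]
and $W_f(P,Q)\to0$ as $|P-Q|\to\infty$. It is additive under composition, and it
extends continuously to non-zero tangent vectors by
$W_f(P;v)=\lim_{t\downarrow0}W_f(P,P+tv)$. The theorem of Florio
\cite[Corollary 3.1]{Fl} says that for any $P\neq Q$,
\begin{equation}\label{florio}
W_f(P,Q)=W_f(R;Q-P)\quad\mbox{for some $R$ on the segment $[P,Q]$.}
\end{equation}
(In \cite{Fl} both sides are normalised using an isotopy, which changes them by
the same constant.)

We say that $f\in\mathcal D$ is {\it guided} if there is a foliation of $\C$ by
graphs over the $x$-axis, of uniformly bounded slope, which $f$ carries to another
foliation of this kind, preserving the direction of increasing $x$ on the leaves.
A map $F\in\mathcal D$ is {\it admissible} if for some $\ep>0$:
\begin{enumerate}
\item[(A1)] $\ep\leq x(FP)-x(P)\leq1-\ep$ for all $P$;
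\item[(A2)] $W_F(P,Q)\geq-\pi+\ep$ for all $P\neq Q$;
\item[(A3)] $F=F_2\circ F_1$, where $F_1,F_2\in\mathcal D$ are guided.
\end{enumerate}
These conditions persist, with a smaller $\ep$, if $F$ is conjugated by a shear
$(x,y)\mapsto(x+\kappa y,y)$ with $\kappa$ small.

By an {\it annular section} of $\phi^t$ we mean an embedded compact annulus $S$
which is a global surface of section, and whose oriented boundary is a positive
Hopf link of periodic orbits $\gamma_0,\gamma_1$. We require that the return time
and the return map extend smoothly to $\partial S$, where they describe the motion
of normal directions under the linearised flow. (The section is then
$\partial$-strong, in the language of \cite{FH}.) Identify the interior of $S$
with $\A=\C/\Z$ in such a way that $y\to-\infty$ at $\gamma_0$, $y\to+\infty$ at
$\gamma_1$, and $x$ extends to $\partial S$ and increases along $\gamma_0$. Lift the
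return map to a map $F$ of $\C$ by asking that, on $\gamma_0$, the displacement
$x(FP)-x(P)$ be the increase of $x$ along $\gamma_0$ during the return time. The
hypothesis of Theorem A is that $F$ is admissible for some such identification.
We also write $F$ for the return map on $\A$.

Choose an isotopy $(F^{(t)})_{0\leq t\leq1}$ from the identity to $F$, through
lifts of diffeomorphisms of $S$. It identifies
$\S^3\setminus(\gamma_0\cup\gamma_1)$ with $\R/\Z\times\A$, so that the
trajectories leaving $S$ become the curves $t\mapsto(t,F^{(t)}P)$. The angle
through which $F^{(t)}Q-F^{(t)}P$ turns is $W_F(P,Q)$, because both are continuous
determinations of the same angle and both vanish when $Q-P$ is a large integer.

A {\it braid of type $(N,n)$} is a closed curve $a$ in $\R/\Z\times\A$ along which
$t$ increases, and which winds $N$ times in $t$ and $n$ times in $x$. Then
\begin{equation}\label{binding}
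\lk(a,\gamma_1)=n,\qquad\lk(a,\gamma_0)=N-n.
\end{equation}
Indeed, by the choice of the lift, a loop close to $\gamma_0$ which winds $n$
times in $x$ is homotopic in $\S^3\setminus\gamma_1$ to $n$ times $\gamma_0$. This
gives the first equality. The sum of the two linking numbers is the intersection
number of $a$ with $S$, which is $N$.

\subsection{A sum of non-negative terms}

Let $a$ and $b$ be disjoint braids of types $(N,n)$ and $(N',n')$, in general
position. A {\it crossing} is a point of $a$ and a point of $b$ with the same $t$
and the same $x$. Count it as $+1$ if the vector joining the two points passes
through the vertical counterclockwise, that is, if the lower point overtakes the
upper one, and as $-1$ otherwise. Let $M(a,b)$ be the total.

\begin{lemma}\label{formula}
$2\lk(a,b)=n(N'-n')+n'(N-n)+M(a,b)$.
\end{lemma}

\begin{proof} When a strand of $a$ is moved through a strand of $b$, $\lk(a,b)$
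changes by $\pm1$ and $M(a,b)$ by $\pm2$, with a fixed relative sign $e$. Hence
$2\lk-eM$ depends only on the types. If $a$ lies entirely below $b$, then $a$ can
be pushed to $n$ times $\gamma_0$, so $\lk(a,b)=n(N'-n')$ by (\ref{binding}). In
this case $M$ is the net number of times that $a$ overtakes $b$, namely
$nN'-n'N$. If $a$ lies entirely above $b$, the two values are $n'(N-n)$ and
$n'N-nN'$. Comparing the two cases gives $e=1$ and the formula.
\end{proof}

The lemma holds equally after a shear of the coordinates.

Two arcs $I,J$ of $\R/\Z$ with no common end point are in one of four positions.
They are {\it disjoint}, or {\it nested} (one contains the other), or {\it linked}
(each contains exactly one end point of the other), or {\it covering} (their union
is the circle). Let $|I\triangle J|$ be the length of the symmetric difference,
and set
\[\chi(I,J)=1-|I\triangle J|>0\quad\mbox{if $I,J$ are linked,}\qquad
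\chi(I,J)=0\quad\mbox{otherwise.}\]
The next lemma is a two-cycle version of the identity between crossings and
alignments in \cite{C}; see also \cite{P} for alignments of chord diagrams.

\begin{lemma}\label{corteel}
Let $I_1,\dots,I_N$ be positively oriented arcs of length less than $1$, each
starting where the previous one ends, and closing up after $n$ turns. Let
$J_1,\dots,J_{N'}$ be another such sequence, closing up after $n'$ turns and having
no end point in common with the first. Then
\[n(N'-n')+n'(N-n)=\#\{(i,j):I_i,J_j\mbox{ nested}\}+\sum_{i,j}\chi(I_i,J_j).\]
\end{lemma}

\begin{proof} Apart from end points, each point of the circle lies in $n$ of the
$I_i$ and in $n'$ of the $J_j$. Hence $\sum|I_i\cap J_j|=nn'$. Counting the end
points of each arc which lie in the other arc of a pair, we also get
\begin{equation}\label{count}
\#\{\mbox{nested}\}+\#\{\mbox{linked}\}+2\,\#\{\mbox{covering}\}=nN'+n'N.
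\end{equation}
For an arc $I$, let $f_I(u)$ be the signed distance along $I$ from its midpoint to
$u$ if $u\in I$, and $0$ otherwise. For $I=[u,v]$ and $J=[u',v']$ put
\[h(I,J)=f_I(u')-f_I(v')+f_J(u)-f_J(v).\]
The sum of $h(I_i,J_j)$ over all pairs telescopes to zero. A direct computation
shows that $h(I,J)+|I\cap J|$ equals $0$ for disjoint or nested arcs,
$\frac12|I\triangle J|$ for linked arcs, and $1$ for covering arcs. Therefore
\[\sum_{\rm linked}|I_i\triangle J_j|+2\,\#\{\mbox{covering}\}=2nn'.\]
Subtracting this from (\ref{count}) gives the lemma.
\end{proof}

Suppose now that $F$ is admissible. Let $P,Q\in\C$ be such that $x(P)$ and $x(FP)$
differ modulo $1$ from $x(Q)$ and $x(FQ)$. Let $m(P,Q)$ be the signed number of
times that $F^{(t)}Q-F^{(t)}P$ is vertical. It is determined by $\arg(Q-P)$ and
$W_F(P,Q)$, and it vanishes when $|x(P)-x(Q)|$ exceeds a fixed constant. Let
$r(P,Q)=1$ if $F$ reverses the order of the abscissae of $P$ and $Q$, and
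$r(P,Q)=0$ otherwise. Then $m\equiv r$ modulo $2$, and $m\geq-1$ by (A2). Hence
\begin{equation}\label{mr}
m(P,Q)+r(P,Q)\geq0.
\end{equation}
Let $I(P)$ be the arc of $\R/\Z$ from $x(P)$ to $x(FP)$. By (A1), the sum
$\sum_{k\in\Z}r(P,Q+k)$ is $1$ if $I(P)$ and $I(Q)$ are nested and $0$ otherwise.
We define a non-negative function on such pairs of points of $\A$ by
\[w(P,Q)=\chi(I(P),I(Q))+\sum_{k\in\Z}(m+r)(P,Q+k).\]

\begin{proposition}\label{estimate}
Let $P,Q\in\A$ have orbits with no abscissa in common. Let $a$ be the loop which
follows the flow from $P$ to $F^NP$ and returns to $P$ along a segment in $\A$ of
length less than $\ep$. Let $b$ be formed in the same way from $Q$ and $F^{N'}Q$.
Then, for a constant $C$ depending only on $F$,
\[2\lk(a,b)\geq\sum_{i=0}^{N-2}\sum_{j=0}^{N'-2}w(F^iP,F^jQ)-C(N+N').\]
\end{proposition}

\begin{proof} A small deformation turns $a$ and $b$ into braids, in which the
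closing segments are part of the last strands. The arcs of $\R/\Z$ defined by the
strands satisfy the hypotheses of Lemma \ref{corteel}. By Lemmas \ref{formula} and
\ref{corteel}, $2\lk(a,b)$ is a sum over pairs of strands, and a pair which involves
no last strand contributes $w(F^iP,F^jQ)$. A segment subtends an angle at most
$\pi$ from any point, so by (A2) each of the remaining $N+N'-1$ contributions is
bounded below by a constant.
\end{proof}

\section{Strict positivity}

Throughout this section $F$ is admissible. Our aim is to show that $w$ cannot
vanish almost everywhere. Write
\[x_0(P)=x(P),\qquad x_1(P)=x(F_1P),\qquad x_2(P)=x(FP).\]
Suppose that $P\neq Q$, $x_0(P)\leq x_0(Q)$ and $x_2(P)\geq x_2(Q)$. We may then
define angles in $[-\pi/2,\pi/2]$ by
\[\alpha(P,Q)=\arg(Q-P),\qquad\beta(P,Q)=\arg(FP-FQ).\]
We say that {\it $P$ passes over $Q$}, and write $P\ov Q$, if in addition
\[W_F(P,Q)=\beta(P,Q)-\alpha(P,Q)-\pi.\]
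This relation is closed among pairs of distinct points. When the two inequalities
are strict, it means that $m(P,Q)=-1$. By (A2),
\begin{equation}\label{gain}
P\ov Q\quad\Longrightarrow\quad\beta(P,Q)\geq\alpha(P,Q)+\ep.
\end{equation}

\subsection{A comparison principle}

We picture a point $P$ by its image $F_1P$ in the {\it middle plane}. By (A3) this
plane carries two foliations by graphs, one associated with $F_1$ and one with
$F_2$. Let $g$ and $g'$ be continuous functions which label their leaves and
increase with the height. Along a level curve of $g$, the functions $x_0$ and $x_1$
increase together. Along a level curve of $g'$, so do $x_1$ and $x_2$. On a level
curve of $x_0$, $g$ increases with $y(P)$, and on a level curve of $x_2$, $g'$
increases with $y(FP)$. Define
\[\Lambda_P=\{g=g(P),\ x_1\leq x_1(P)\}\cup\{g'=g'(P),\ x_1\geq x_1(P)\}.\]
This is a graph in the middle plane, made of a left half and a right half.

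\begin{lemma}\label{below}
Suppose that $P\neq Q$, $x_0(P)\leq x_0(Q)$ and $x_2(P)\geq x_2(Q)$. Then
$Q\notin\Lambda_P$, and $P\ov Q$ if and only if $Q$ lies below $\Lambda_P$.
\end{lemma}

\begin{proof} Away from $P$ we have $x_0<x_0(P)$ on the left half of $\Lambda_P$ and
$x_2>x_2(P)$ on the right half. This gives the first claim.

On the complement of the left half, let $\theta_1$ be the continuous branch of
$\arg(F_1Q-F_1P)$ which equals $-\pi/2$ vertically below $F_1P$. Then
$\theta_0=\theta_1-W_{F_1}(P,Q)$ is a branch of $\arg(Q-P)$ which tends to $-\pi/2$
far down this vertical. Since the left half is also a graph over
$(-\infty,x_0(P)]$ in the initial plane, $\theta_0=\alpha(P,Q)$ wherever
$x_0(Q)\geq x_0(P)$. In the same way, on the complement of the right half we obtain
a branch $\theta_1'$ with the same normalisation, and
$\theta_1'+W_{F_2}(F_1P,F_1Q)=\beta(P,Q)-\pi$ wherever $x_2(Q)\leq x_2(P)$. Hence
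\[W_F(P,Q)=\beta(P,Q)-\alpha(P,Q)-\pi+(\theta_1-\theta_1').\]
The last term is $0$ below $\Lambda_P$ and $2\pi$ above it.
\end{proof}

\begin{lemma}\label{top}
Let $\mathcal P$ be a non-empty finite set, and let $s,t\in\R$ satisfy $x_0(P)<s$ and
$x_2(P)>t$ for all $P\in\mathcal P$. Put
\[\mathcal Q=\{Q:\ x_0(Q)\geq s,\ x_2(Q)\leq t,\ P\ov Q\mbox{ for all }
P\in\mathcal P\}.\]
Suppose that $\mathcal Q$ contains points $Q_1$ and $Q_0$ with $x_0(Q_1)=s$ and
$x_2(Q_0)=t$. Then it contains a point $Q^*$ with
\[x_0(Q^*)=s,\quad x_2(Q^*)=t,\quad y(Q^*)\geq y(Q_1),\quad y(FQ^*)\geq y(FQ_0).\]
\end{lemma}

\begin{proof} Let $\mathcal K=\{x_0\geq s,\ x_2\leq t\}$. By Lemma \ref{below},
$\mathcal K$ misses the graphs $\Lambda_P$, $P\in\mathcal P$, and $\mathcal Q$ is the
part of $\mathcal K$ which lies below all of them. So $\mathcal Q$ is open and closed
in $\mathcal K$. As $x_1$ is bounded on $\mathcal K$, heights are bounded above on
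$\mathcal Q$.

Let $Q'$ maximise $g$ on $\mathcal Q\cap\{x_0=s\}$, and let $Q''$ maximise $g'$ on
$\mathcal Q\cap\{x_2=t\}$. Then $x_2(Q')=t$, since otherwise we could move $Q'$
upwards along $\{x_0=s\}$ without leaving $\mathcal Q$. Likewise $x_0(Q'')=s$. It
suffices to show that $Q'=Q''$. If not, then
\[g(Q')>g(Q''),\qquad g'(Q')<g'(Q''),\]
and in particular $x_1(Q')\neq x_1(Q'')$.

If $x_1(Q')>x_1(Q'')$, then $Q'$ lies below $\Lambda_{Q''}$, so $Q''\ov Q'$. But
$\alpha(Q'',Q')=\pi/2$, which contradicts (\ref{gain}).

If $x_1(Q')<x_1(Q'')$, the two inequalities above show that the $g$-leaf through
$Q'$ meets the $g'$-leaf through $Q''$ at a point $R$ with
$x_1(Q')<x_1(R)<x_1(Q'')$. Then $x_0(R)>s$ and $x_2(R)<t$. Moreover $R$ lies below
$\Lambda_P$ for each $P\in\mathcal P$. For if $x_1(R)\leq x_1(P)$ then
$g(R)=g(Q')<g(P)$, while if $x_1(R)\geq x_1(P)$ then $g'(R)=g'(Q'')<g'(P)$. Thus $R$
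is an interior point of $\mathcal Q$. Moving vertically upwards from $R$ in the
middle plane, we reach a point of $\mathcal Q\cap\partial\mathcal K$ at which
$g>g(Q')$ and $g'>g'(Q'')$. This contradicts the choice of $Q'$ or of $Q''$.
\end{proof}

The next lemma extends (\ref{gain}) to the case where the two angles belong to
different pairs.

\begin{lemma}\label{bridge}
Suppose that $P_i\ov Q_j$ for all $i,j\in\{0,1\}$, and that
\begin{align*}
&x_0(P_0)\leq x_0(P_1)<x_0(Q_1)\leq x_0(Q_0),\\
&x_2(Q_1)\leq x_2(Q_0)<x_2(P_0)\leq x_2(P_1).
\end{align*}
Then $\beta(P_0,Q_0)>\alpha(P_1,Q_1)$.
\end{lemma}

\begin{proof} Let $Q^*$ be given by Lemma \ref{top} with $\mathcal P=\{P_0,P_1\}$,
$s=x_0(Q_1)$ and $t=x_2(Q_0)$. That lemma uses only (A2) and (A3). Conjugation by
$z\mapsto-z$ preserves these conditions and reverses the relation $\ov$. So a second
application, with the set $\{Q^*\}$ in the role of $\mathcal P$, gives a point
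$P^*\ov Q^*$ with
\[x_0(P^*)=x_0(P_1),\quad x_2(P^*)=x_2(P_0),\quad y(P^*)\leq y(P_1),\quad
y(FP^*)\leq y(FP_0).\]
Therefore
$\alpha(P_1,Q_1)\leq\alpha(P^*,Q^*)<\beta(P^*,Q^*)\leq\beta(P_0,Q_0)$.
\end{proof}

\subsection{Invariant measures}

Let $\mu$ and $\nu$ be ergodic $F$-invariant probability measures on $\A$ which are
not both carried by the same periodic orbit. Then $\mu\times\nu$ gives no mass to the
diagonal. Two distinct points of $\A$ acquire the same abscissa for at most countably
many shears. By Fubini's theorem, after a suitable small shear we may therefore
assume that $x(P)\neq x(Q)$ for almost every $(P,Q)$. By invariance, the orbits of
almost every pair then have no abscissa in common.

\begin{proposition}\label{positive}
The function $w$ is positive on a set of positive $\mu\times\nu$-measure.
\end{proposition}

\begin{proof} Suppose that $w=0$ almost everywhere.

\smallskip

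{\it The supports are separated.} For almost every pair, $I(P)$ and $I(Q)$ are not
linked, so $x(P)$ and $x(FP)$ lie both inside or both outside $I(Q)$. By ergodicity of
$\mu$, the set $\{P:x(P)\in I(Q)\}$ has $\mu$-measure $0$ or $1$ for $\nu$-almost every
$Q$. Let $\Phi$ be the distribution function of $x$ under $\mu$, extended to $\R$ by
$\Phi(u+1)=\Phi(u)+1$. We have shown that $\Phi\circ x$ modulo $1$ is $F$-invariant
$\nu$-almost everywhere, and hence it is constant. A level set of $\Phi$ is an interval
whose interior has no $\mu$-mass. Thus there are numbers $u\leq v\leq u+1$ such that,
modulo $1$, $\mu$ is carried by $\{u\leq x\leq v\}$ and $\nu$ by
$\{v\leq x\leq u+1\}$. By (A1) neither interval is a point.

Let $A$ and $B$ be the parts of the lifted supports of $\mu$ and $\nu$ which lie in
these two strips. By (A1), $A$ is the disjoint union of the closed sets
\[A^0=\{P\in A:FP\in A\},\qquad A^1=\{P\in A:FP\in A+1\},\]
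and similarly $B=B^0\cup B^1$. No orbit can make more than $1/\ep$ consecutive steps of
the same type, since its abscissa in the strip would move monotonically by at least
$\ep$ at each step. In particular the four sets are non-empty. For almost every
$(P,Q)\in A^1\times B^0$ we have $r(P,Q)=1$, and so $m(P,Q)=-1$ because $w=0$. The same
holds for $(Q,P+1)$ when $(P,Q)\in A^0\times B^1$. By continuity, for all pairs of
distinct points,
\begin{equation}\label{over}
P\ov Q\ \mbox{ if }P\in A^1,\ Q\in B^0;\qquad
Q\ov P+1\ \mbox{ if }Q\in B^1,\ P\in A^0.
\end{equation}

\smallskip

{\it The supports are compact.} The height changes by a bounded amount at each step. If
$A$ were unbounded below, then $A^1$ would be too. For a fixed $Q\in B^0$ and a very low
$P\in A^1$ we would have $\alpha(P,Q)$ close to $\pi/2$ and $\beta(P,Q)$ close to
$-\pi/2$, contradicting (\ref{over}) and (\ref{gain}). If $A$ were unbounded above, a
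very high $P\in A^0$ and a fixed $Q\in B^1$ would give the same contradiction for the
pair $(Q,P+1)$. The argument for $B$ is the same.

Let $P^-$ and $P^+$ be any points of $A$ with least and greatest abscissa, and define
$Q^\pm\in B$ likewise. By (A1),
\begin{equation}\label{types}
P^-,\ F^{-1}P^+\in A^0,\qquad P^+,\ F^{-1}(P^-+1)\in A^1,
\end{equation}
and the corresponding statements hold for $B$.

\smallskip

{\it There are gaps between the supports.} We claim that $x(P^+)<x(Q^-)$ and
$x(Q^+)<x(P^-)+1$. By symmetry it is enough to exclude $x(P^+)=x(Q^-)$, so assume this
equality. If $P^+\neq Q^-$, then (\ref{over}) and (\ref{types}) give
\[P^+\ov Q^-,\qquad F^{-1}(Q^-+1)\ov F^{-1}P^++1.\]
The angle $\arg(Q^--P^+)=\pm\pi/2$ is the angle $\alpha$ of the first pair and the angle
$\beta$ of the second. Either sign contradicts (\ref{gain}).

Hence every rightmost point of $A$ equals every leftmost point of $B$. Call this point
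$P$. Then $FP\in B\cap(A+1)$, so $FP$ is rightmost in $B$ and leftmost in $A+1$. It
follows that $F^2P\in(A+1)\cap(B+1)$, and so $F^2P=P+1$. Since $\mu$ and $\nu$ are not
both carried by this periodic orbit, there are distinct points $P'\in A$ and $Q'\in B$
arbitrarily close to $P$. They follow the orbit of $P$ for as long as we wish, and
meanwhile (\ref{over}) gives
\[P'\ov Q',\qquad FQ'\ov FP',\qquad F^2P'\ov F^2Q',\quad\dots\]
The angle $\beta$ of each pair is the angle $\alpha$ of the next. By (\ref{gain}) these
angles increase by at least $\ep$ at each step, although they lie in $[-\pi/2,\pi/2]$.
This proves the claim.

\smallskip

{\it Conclusion.} By (\ref{over}), (\ref{types}) and the claim, Lemma \ref{bridge}
applies to
\[P_1=P^+,\quad P_0=F^{-1}(P^-+1),\quad Q_1=Q^-,\quad Q_0=F^{-1}Q^+.\]
It gives $\arg(P^-+1-Q^+)>\arg(Q^--P^+)$. The same argument with $(B,A+1)$ in place of
$(A,B)$ gives the opposite strict inequality, a contradiction.
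\end{proof}

\section{Right-handed return maps}

We can now prove the criterion.

\medskip

\noindent{\bf Theorem A.} {\it A flow on $\S^3$ which has an annular section with
admissible return map is right-handed.}

\medskip

\begin{proof} The return time is bounded above and below by positive constants, so the
duration of a long trajectory is comparable to its number $N$ of returns. By
(\ref{binding}) and (A1), a closed-up trajectory with $N$ returns links each of
$\gamma_0,\gamma_1$ at least $\ep N-O(1)$ times. Together with
$\lk(\gamma_0,\gamma_1)=1$, this gives (R1) when one of the two measures is carried by
$\partial S$. The same count for the extended return map on $\partial S$ gives (R2) for
$\gamma_0$ and $\gamma_1$.

In the remaining cases of (R1) the two measures induce ergodic probability measures
$\mu,\nu$ on $\A$, to which Proposition \ref{positive} applies after a shear. The
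two-parameter ergodic theorem \cite{D} states that the averages of a bounded function
over rectangles, under two commuting measure preserving maps, converge almost everywhere
as both sides of the rectangle tend to infinity. We apply it to $F\times{\rm id}$ and
${\rm id}\times F$, which together act ergodically. For almost every $(P,Q)$ it gives
\[\lim_{N,N'\to\infty}\frac1{NN'}\sum_{i<N}\sum_{j<N'}\min\{w,1\}(F^iP,F^jQ)
=\int\min\{w,1\}\,d(\mu\times\nu)>0.\]
The loops $k(T,p)$ and $k(T',q)$ differ from loops as in Proposition \ref{estimate} only
in the choice of the short closing segments. Such a segment winds a bounded amount around
any flow line, and the other loop passes by it $O(N+N')$ times. So this choice changes the
linking number by $O(N+N')$, and (R1) follows from Proposition \ref{estimate}.

It remains to prove (R2) for a periodic orbit $a$ other than $\gamma_0,\gamma_1$. Let it
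have type $(N,n)$ and meet $S$ at $P_0,\dots,P_{N-1}$. After a shear these points have
distinct abscissae. Let $\omega$ be the asymptotic angle through which $DF^N$ turns tangent
vectors at $P_0$, per period. By (A2), $\omega\geq N(-\pi+\ep)$. Push $a$ off itself along a
framing which turns through a total angle $\Omega$ in the coordinate $z$, obtaining $a'$. By
Lemma \ref{formula},
\[\lk(a,a')=n(N-n)+\frac12\sum_{i\neq j}\sum_{k\in\Z}m(P_i,P_j+k)+\frac{\Omega}{2\pi}.\]
The rotation number in the Seifert framing is $\rho=\lk(a,a')+(\omega-\Omega)/2\pi$. Put
$\sigma=\sum_{i\neq j}\sum_kr(P_i,P_j+k)$. The inequality (\ref{mr}) holds for these pairs
as well, so
\[\rho\geq n(N-n)-\frac{\sigma+N}2+\frac{N\ep}{2\pi}.\]
Now apply Lemma \ref{corteel} to the two sequences of arcs with end points $x(F^iP_0)$ and
$x(F^iP_0)+(-1)^i\eta$, where $0\leq i\leq2N$ and $\eta>0$ is small. Each has $2N$ arcs and
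makes $2n$ turns. The $4N$ pairs of arcs whose indices agree modulo $N$ are nested, and there
are $4\sigma$ other nested pairs. Hence $4\sigma+4N\leq8n(N-n)$, and
$\rho\geq N\ep/2\pi>0$.
\end{proof}

\section{Chords of a simple closed geodesic}

In this section $\S^2$ carries a Riemannian metric with $K\geq1$ and injectivity radius at
least $\pi/2$. The arguments are classical ones from comparison geometry (cf. \cite{Kl}), and
we give them in full because we need the cases of equality.

Normal Jacobi fields are identified with solutions of $J''+KJ=0$. Consecutive zeros of such a
field are at least $\pi/2$ and at most $\pi$ apart. By the {\it turning angle} $\Theta$ of a
non-zero field $J$ along a geodesic segment we mean the increase of $\arg(J-iJ')$. This
argument has derivative $(KJ^2+J'^2)/(J^2+J'^2)$. So $\Theta$ is at least the length of the
segment, with equality only if $K\equiv1$ along it.

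\begin{lemma}\label{loop}
Every geodesic loop has length at least $\pi$. If its length is $\pi$, then $K$ is not
identically $1$ along it.
\end{lemma}

\begin{proof} Two distinct geodesic segments from $p$ to $q$ have total length at least $\pi$.
Otherwise both would stay in the open ball of radius $\pi/2$ about $p$, so both would be shorter
than $\pi/2$, which is impossible. Cutting a loop at its midpoint gives the first claim.

Suppose that $\gamma$ is a loop of length $\pi$ with $K\equiv1$ along it. Its two halves have no
conjugate points. So any two points near $\gamma(0)$ and $\gamma(\pi/2)$ are joined by two
distinct geodesics close to these halves, each minimising length among nearby curves with the
same end points. Their total length is at least $\pi$, and hence $\gamma$ minimises length among
nearby closed curves. It is therefore a closed geodesic. But moving a closed geodesic along its
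unit normal shortens it, since $K>0$.
\end{proof}

Fix a simple closed geodesic $c$, which exists by the theorem of Lusternik and Schnirelmann. Its
length $L$ is at least $\pi$.

\begin{lemma}\label{upper}
Let $\gamma:[0,\pi]\to\S^2$ be a unit speed geodesic which misses $c$ for $0<t<\pi$. Then both end
points of $\gamma$ lie on $c$, and $K\equiv1$ along $\gamma$.
\end{lemma}

\begin{proof} Let $d(t)$ be the distance from $\gamma(t)$ to $c$. Fix $t_0\in(0,\pi)$, and let
$\sigma:[0,d_0]\to\S^2$ be a shortest segment from $c$ to $\gamma(t_0)$. The second variation along
the normal field $\cos(\pi s/2d_0)$ shows that $d_0\leq\pi/2$, with equality only if $K\equiv1$
along $\sigma$.

Let $a$ and $b$ be the components of $\dot\gamma(t_0)$ tangent and normal to $\sigma$. Take
$0<k\leq1$ with $kd_0<\pi/2$. Vary $\sigma$ through curves from $c$ to $\gamma(t)$, with normal
variation field $V(s)=b\cos(ks)/\cos(kd_0)$. Their lengths $l(t)$ satisfy $l\geq d$, $l(t_0)=d_0$,
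$l'(t_0)=a$, and
\[l''(t_0)=\int_0^{d_0}(V'^2-KV^2)\,ds\leq-kb^2\tan(kd_0).\]
Thus $u=\sin(kl)$ is an upper barrier for $\sin(kd)$ at $t_0$, and
\begin{equation}\label{barrier}
u''(t_0)+k^2u(t_0)\leq0.
\end{equation}
The inequality is strict if $b\neq0$ and $K(\gamma(t_0))>1$.

For $k<1$ this holds at every $t_0$, and it says that $\sin(kd(t))/\sin(kt)$ is a concave function of
$-\cot(kt)$. Letting $k\to1$, we see that $\sin d(t)/\sin t$ is a positive concave function of
$-\cot t\in\R$. It is therefore a constant $h\in(0,1]$, and so $d(0)=d(\pi)=0$.

If $h=1$, then $d(\pi/2)=\pi/2$. Both halves of $\gamma$ are then shortest segments to $c$ of length
$\pi/2$, and $K\equiv1$ along them. If $h<1$, then $d<\pi/2$ and $|d'|<1$, so we may take $k=1$, and
$b\neq0$. As $\sin d=h\sin t$, equality must hold in (\ref{barrier}), and again $K(\gamma(t_0))=1$.
\end{proof}

Let ${\bf n}$ be the unit normal to $c$ pointing to its left. The {\it Birkhoff annuli} $A_+$ and $A_-$
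consist of the vectors
\[\cos\eta\,\dot c(s)\pm\sin\eta\,{\bf n}(s),\qquad s\in\R/L\Z,\quad0\leq\eta\leq\pi.\]
By Lemma \ref{upper}, every geodesic other than $c$ crosses $c$ in the future and in the past. A vector
in the interior of $A_\pm$ therefore determines a {\it chord}, the geodesic segment up to the next
crossing, and this chord ends in $A_\mp$. Let $\tau$ be its length. The signed distance from $c$ along the
geodesic, divided by $\sin\eta$, extends smoothly to $\eta=0,\pi$, where it becomes a Jacobi field along
$c$. The zeros of this field are simple. Hence $\tau$ extends smoothly to the closed annuli, and the
transition maps $A_\pm\to A_\mp$ extend to diffeomorphisms which preserve $\{\eta=0\}$ and $\{\eta=\pi\}$
(cf. \cite{ABHS}). For a boundary vector, the chord is taken to be the segment of $c$ up to the first
conjugate point.

\begin{lemma}\label{chords}
Every chord, including those of boundary vectors, has the following properties.
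\begin{enumerate}
\item Its length satisfies $\pi/2\leq\tau\leq\pi$, and its end points are distinct.
\item Every non-zero Jacobi field has turning angle $\Theta>\pi/2$ along it.
\item A non-zero Jacobi field which vanishes at its midpoint has no other zero on it.
\end{enumerate}
\end{lemma}

\begin{proof} We have $\tau\leq\pi$, with equality only if $K\equiv1$ along the chord. This follows from
Lemma \ref{upper} for interior vectors and from Sturm comparison for boundary vectors. By Lemma \ref{loop}
the end points are then distinct. Property (3) also follows: either $\tau/2<\pi/2$, or $K\equiv1$ along the
chord and zeros of Jacobi fields are $\pi$ apart.

Next, a chord on which $\tau$ attains its minimum must contain a point conjugate to its initial point. This
is clear for boundary vectors. Consider an interior chord without conjugate points. Any two points of $c$
near its end points are joined by a nearby chord, which minimises length among nearby curves joining them.
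If $\tau$ were minimal, the chord would thus be a local minimum of length among curves with end points on
$c$. It would then meet $c$ orthogonally at both ends, and moving it along its unit normal would shorten it,
since $K>0$ and $c$ is a geodesic.

It follows that $\tau\geq\pi/2$, and that a chord of length $\pi/2$ has conjugate end points, so that $K$ is
not identically $1$ along it. This completes the proof of (1) and gives (2).
\end{proof}

\section{Right-handed Riemannian metrics}

The unit tangent bundle of a metric on $\S^2$ is doubly covered by $\S^3$, and the geodesic flow lifts to a
Reeb flow there. For the round metric the lift is the Hopf flow (cf. \cite[Section 4]{HP}).

\medskip

\noindent{\bf Theorem B.} {\it Consider a Riemannian metric on $\S^2$ with $K\geq\delta>0$ and with
injectivity radius at least $\pi/(2\sqrt{\delta})$. Then its geodesic flow lifts to a dynamically convex and
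right-handed Reeb flow on $\S^3$.}

\medskip

\begin{proof} After rescaling we may take $\delta=1$, and we keep the notation of section five. The tangent
lift of the simple curve $c$ is not contractible. So the preimage $S$ of $A_+$ in $\S^3$ is a single annulus,
with coordinates $(s,\eta)\in\R/2L\Z\times[0,\pi]$, bounded by two orbits $\gamma_0=\{\eta=0\}$ and
$\gamma_1=\{\eta=\pi\}$ of period $2L$. A diffeomorphism of $\S^2$ which takes $c$ to a great circle identifies
$S$, together with the orientations, with the corresponding annulus for the Hopf flow. Hence its oriented
boundary is a positive Hopf link, and by section five it is an annular section.

On the preimages of both $A_+$ and $A_-$ we use the coordinates
\[x=\frac{s}{2L},\qquad y=\frac1{2L}\log\tan\frac\eta2.\]
Let $F_1$ and $F_2$ be the transition maps $A_+\to A_-$ and $A_-\to A_+$, lifted to $\C$ so that they increase
$x$ by $\tau/2L$ at $\eta=0$. They come from diffeomorphisms of closed annuli, so they belong to $\mathcal D$.
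The lifted return map is $F=F_2\circ F_1$, and we check that it is admissible.

At $\eta=0$ we have $\tau\leq\pi\leq L$. By Lemma \ref{chords}(1), the displacement of $F_1$ or $F_2$ in $x$ is
never a multiple of $1/2$. It therefore lies in $(0,1/2)$ on the whole closed annulus, and (A1) follows by
compactness.

A tangent vector $(\dot s,\dot\eta)$ to $A_\pm$ defines a Jacobi field with $J=\mp\dot s\sin\eta$ and
$J'=\pm\dot\eta$. In our coordinates this reads
\begin{equation}\label{jacobi}
\dot x+i\dot y=\mp\frac{J-iJ'}{2L\sin\eta}.
\end{equation}
So for $f=F_1$ or $F_2$ we have $W_f(P;v)\equiv\Theta-\pi$ modulo $2\pi$, where $\Theta$ is the turning angle of
the corresponding Jacobi field along the chord of $P$. The difference between the two sides is continuous, hence
constant. To evaluate it, take $v$ pointing vertically upwards and let $y(P)\to-\infty$. Then $\Theta\to\pi$. The
image of the vertical half-line below $P$ has almost vertical tangents, and so almost vertical secants, which gives
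$W_f(P;v)\to0$. Thus
\[W_f(P;v)=\Theta-\pi.\]
By Lemma \ref{chords}(2) and compactness, $\Theta\geq\pi/2+\ep$ for some $\ep>0$. Now (\ref{florio}) gives
$W_f\geq-\pi/2+\ep$ on all pairs of distinct points, and (A2) follows by additivity.

For (A3), consider on each chord a non-zero Jacobi field $J$ which vanishes at the midpoint. By (\ref{jacobi}) it
defines a line field on the annulus of departure, with slope $-J'(0)/J(0)$. The image of this line field on the
annulus of arrival has slope $-J'(\tau)/J(\tau)$. By Lemma \ref{chords}(3) and compactness both slopes are bounded,
so the integral curves are graphs over the whole $x$-axis. The numbers $J(0)$ and $J(\tau)$ have opposite signs, and
the sign in (\ref{jacobi}) also changes between the two annuli. So the direction of increasing $x$ is preserved, and
$F_1$ and $F_2$ are guided. By Theorem A the flow is right-handed.

Finally, by (A1), a periodic orbit other than $\gamma_0,\gamma_1$ returns to $S$ at least twice, so it consists of at
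least four chords. By Lemma \ref{chords}(2) every Jacobi field has turning angle greater than $2\pi$ along it. The same
holds along $\gamma_0$ and $\gamma_1$, by Lemma \ref{loop}. Since $(J,J')$ is a global trivialisation of the contact
structure, all periodic orbits have Conley-Zehnder index at least three \cite[Section 3]{HWZ}.
\end{proof}

\begin{remark}\label{sharp}{\rm Theorem B is sharp. The following examples are of the kind found in \cite{DR}. Given
$\ep>0$, choose a smooth function $k:[0,1/2]\to[1,4+\ep]$, constant near $0$ and equal to $1$ near $1/2$, such that
\begin{equation}\label{closing}
\int_0^{1/2}2u\,k(u)\,du=1.
\end{equation}
This is possible because the constant function $4$ satisfies (\ref{closing}). Let $f$ solve $f''=-k(f)f$ with $f(0)=1/2$
and $f'(0)=0$. By (\ref{closing}), $f$ reaches zero on both sides with slope $\mp1$. So $dr^2+f(r)^2d\varphi^2$ is a smooth
metric on $\S^2$ with $1\leq K\leq4+\ep$. Its equator has length $\pi$, and $K=1$ along it. The return time at $\gamma_0$ is
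then $2\pi$, which is exactly the period of $\gamma_0$. By (\ref{binding}), which does not use admissibility, the rotation
number of $\gamma_0$ in the Seifert framing is zero. The flow is not right-handed.

In the arXiv version of \cite{DR}, Theorem 1.1 lists $\delta=1/4$ itself among the pinching constants of such examples. That
one value is incompatible with Theorem B, and the construction above cannot reach it. Indeed, on a positively curved sphere of
revolution with an equator of length $\pi$, smoothness at a pole forces the curvature of the adjacent hemisphere to satisfy
(\ref{closing}). If $K\leq4$, this gives $K\equiv4$.}
\end{remark}

If $0<K\leq a$ on $\S^2$, then the injectivity radius is at least $\pi/\sqrt a$ by Klingenberg's estimate \cite{Kl}. Theorem B
and Remark \ref{sharp} therefore give:

\begin{corollary}\label{pinch}
The geodesic flows of all $\delta$-pinched Riemannian metrics on $\S^2$ lift to right-handed flows on $\S^3$ if and only if
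$\delta\geq1/4$.
\end{corollary}

By the theorem of Ghys, for a $1/4$-pinched metric every non-empty finite collection of periodic orbits of the lifted flow binds
an open book whose pages are global surfaces of section.

The bound on conjugate points enters the proof through Lemmas \ref{loop} and \ref{chords}. The Riemannian hypothesis enters through
the second variation arguments of section five and through (\ref{jacobi}). We have not been able to remove either assumption, and it
remains open whether every Finsler metric with $K\geq\delta>0$ and $\ell>\pi/\sqrt\delta$ is right-handed.

\end{document}
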